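\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{\mathbf S}
\newcommand{\B}{\mathbf B}
\newcommand{\C}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\title[Huber's inequality in all dimensions]
{Huber's isoperimetric inequality for conformal deformations of Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

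\begin{document}

\begin{abstract}
We extend the Cartan--Hadamard isoperimetric inequality, in every dimension $n\geq3$, to metrics whose curvature may change sign. Deform a Cartan--Hadamard $n$-manifold by a conformal factor whose logarithm is an $(n-1)$-convex function minus a logarithmic potential of mass $\beta<1$. Then the Euclidean inequality holds with the sharp factor $(1-\beta)^{n-1}$, and equality occurs only for balls about the vertex of a round cone. This is an $n$-dimensional form of Huber's inequality, and it gives the optimal constant in Wang's isoperimetric inequality for $Q$-curvature. The corresponding filling inequality holds for cycles of every dimension $m\geq2$. The main step is a sharp bound for the mean curvature, obtained by pairing the mean curvature vectors of the original and the deformed metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a Cartan--Hadamard manifold: it is complete and simply connected, and its sectional curvature is at most zero. As the Cartan--Hadamard conjecture \cite{aubin,bz} predicted, domains in $M$ obey the Euclidean isoperimetric inequality. For surfaces this is a special case of a theorem of Fiala \cite{fiala} and Huber \cite{huber} which allows positive curvature. A disk of area $A$ and boundary length $L$ satisfies $L^2\geq4\pi(1-\beta)A$, where $2\pi\beta$ is the integral of the positive part of its Gauss curvature. We obtain an inequality of this kind in all higher dimensions.

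Fix $o\in M$ and put $r_y\coloneqq\dist(y,\cdot)$. A function $\psi\in\C^2(M)$ is \emph{$m$-convex} if its Hessian has nonnegative trace on every tangent $m$-plane. Given $\psi\in\C^2(M)$ and a nonnegative Borel measure $\mu$ on $M$ of mass $\beta\coloneqq\mu(M)<1$, set
\begin{equation}\label{eq:w}
w(x)\coloneqq\exp\Big(\psi(x)-\int_M\log\frac{r_y(x)}{\sqrt{1+r_y(o)^2}}\,d\mu(y)\Big)\in(0,\infty].
\end{equation}
The denominator serves only to make the integral converge at infinity. We write $|\cdot|_w$ for volume in the metric $w^2g$, that is, the integral of $w^k$ over a $k$-dimensional set or current. The unit ball and unit sphere of $\R^n$ are denoted by $\B^n$ and $\Sph^{n-1}$.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and let $\psi$ be $(n-1)$-convex. Then every bounded set $\Omega\subset M^n$ of finite perimeter and positive volume, with reduced boundary $\Gamma$, satisfies
\begin{equation}\label{eq:main}
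\frac{|\Gamma|_w^n}{|\Omega|_w^{n-1}}\geq(1-\beta)^{n-1}\,\frac{|\Sph^{n-1}|^n}{|\B^n|^{n-1}}.
\end{equation}
Equality holds if and only if $\Omega$ is, up to a null set, a flat geodesic ball of $(M,g)$, the function $\psi$ is constant on this ball, and $\mu$ is $\beta$ times the Dirac mass at its center.
\end{theorem}

For $w=1$ this is the Cartan--Hadamard inequality. After the work of Weil \cite{weil}, Croke \cite{croke}, and Kleiner \cite{kleiner} in dimensions $2$, $4$, and $3$, it was proved by Chen--Ghomi--Wang \cite{cgw5,cgw} up to dimension $9$, and by OpenAI \cite{oai1} in all dimensions. Negative curvature bounds are treated in \cite{oai1,adnr}, and cycles in CAT(0) spaces in \cite{oai2,lytchak}. These results require nonpositive curvature, which $w^2g$ need not have. For instance, $w=|x|^{-\beta}$ turns $\R^n$ into the cone $dt^2+(1-\beta)^2t^2d\theta^2$. Positive curvature occurs even when $\beta=0$, so that the constant is the Euclidean one: take $\psi=|x|^2-(n-1)x_1^2$ on $\R^n$, $n\geq4$.

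As in \cite{kleiner,cgw}, the proof rests on a sharp estimate for mean curvature.

\begin{theorem}\label{thm:CMC}
Let $2\leq m\leq n-1$, let $\psi$ be $m$-convex, and let $\Gamma^m\subset M^n$ be a smooth closed submanifold near which $\mu$ has a bounded density. Then the length $H_w$ of the mean curvature vector of $\Gamma$ in the metric $w^2g$ satisfies
\begin{equation}\label{eq:CMC}
\cW(\Gamma)\coloneqq\int_\Gamma\Big(\frac{H_w}m\Big)^mw^m\geq(1-\beta)^m|\Sph^m|.
\end{equation}
In particular, if $H_w$ is constant, then $|\Gamma|_w\geq\big((1-\beta)m/H_w\big)^m|\Sph^m|$.
\end{theorem}

Round $m$-spheres about the vertex of the above cone give equality. Since the codimension is arbitrary, we also obtain the following extension of Almgren's filling inequality \cite{almgren}, which is sharp on the same spheres.

\begin{theorem}\label{thm:filling}
Let $2\leq m\leq n-1$ and let $\psi$ be $m$-convex. Then every compactly supported integral $m$-cycle $T$ in $M$ bounds a compactly supported integral current $S$ with
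$$
|T|_w^{m+1}\geq(1-\beta)^m\,\frac{|\Sph^m|^{m+1}}{|\B^{m+1}|^m}\,|S|_w^m .
$$
\end{theorem}

When $M=\R^n$, the number $\beta$ may be taken to be a curvature integral, just as for surfaces. The $Q$-curvature of a smooth metric $e^{2u}|dx|^2$ is given by $(-\Delta)^{n/2}u=Qe^{nu}$. The metric is \emph{normal} if $Qe^{nu}$ is integrable and
\begin{equation}\label{eq:normal}
u(x)=\frac1{\gamma_n}\int_{\R^n}\log\frac{|y|}{|x-y|}\,Q(y)e^{nu(y)}\,dy+C,
\qquad\gamma_n\coloneqq\frac{(n-1)!\,|\Sph^n|}2 .
\end{equation}

\begin{corollary}\label{cor:Q}
For a normal metric on $\R^n$, $n\geq3$, and $w\coloneqq e^u$, every smooth bounded domain $\Omega$ satisfies
$$
|\partial\Omega|_w^{\frac n{n-1}}\geq n|\Sph^{n-1}|^{\frac1{n-1}}\Big(1-\frac1{\gamma_n}\int_{\R^n}Q^+e^{nu}\Big)|\Omega|_w .
$$
The constant is optimal for any prescribed values of $\int Q^+e^{nu}<\gamma_n$ and $\int Q^-e^{nu}$.
\end{corollary}

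The link between $Q$-curvature and isoperimetric ratios goes back to Chang--Qing--Yang \cite{cqy}. Under the condition $\int Q^+e^{nu}<\gamma_n$, Wang \cite{wang} proved an isoperimetric inequality with an unspecified constant depending on the integrals of both $Q^+$ and $Q^-$. When $Q$ has one sign, the sharp constant follows from Brendle's theorem \cite{brendle} or from the Cartan--Hadamard inequality; see Li--Xu \cite{li-xu}. We know of no earlier sharp result when $Q$ changes sign.

Our starting point is the sharp Sobolev inequality on submanifolds of $M$ found by OpenAI \cite{oai1}. We use it for the metric $g$ only. The new step is to pass to $w^2g$ by taking the $L^2$ inner product of the two mean curvature vectors. In this product the convex part $\psi$ has a favorable sign. By a Hardy inequality, each unit of mass of $\mu$ costs at most the squared $L^2$ norm of the original mean curvature, wherever that mass lies.

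Section~\ref{sec:data} records the basic facts about mean curvature and the weights. Section~\ref{sec:two} proves the Hardy and Sobolev inequalities at the low regularity that we need, and Section~\ref{sec:pairing} combines them to obtain Theorem~\ref{thm:CMC}. In Section~\ref{sec:extremal} we construct extremal cycles to which that estimate applies. Theorems~\ref{thm:main} and~\ref{thm:filling} follow in Section~\ref{sec:proofs}. Section~\ref{sec:applications} contains the proof of Corollary~\ref{cor:Q}, and a comparison with spherical and hyperbolic cones in the manner of Bol and Alexandrov.

\section{Basic Data}\label{sec:data}

Fix $2\leq m\leq n-1$, and put $\sigma\coloneqq|\Sph^m|$ and $a\coloneqq1-\beta$. Quantities without the subscript $w$ refer to $g$, and $B_R(x)$ is the closed geodesic ball of radius $R$ about $x$.

\subsection{Mean curvature}
Let $\Gamma$ be a nonzero compactly supported integral $m$-varifold in $M$, such as a closed submanifold or the varifold of an integral cycle \cite{federer,simon}. Integrals over $\Gamma$ count multiplicity, and $\top$, $\perp$ denote tangential and normal parts. We say that $\Gamma$ has \emph{bounded mean curvature} if there is a bounded Borel normal field $h$ such that
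\begin{equation}\label{eq:first-variation}
\int_\Gamma\diver_\Gamma Y=m\int_\Gamma\langle h,Y\rangle
\end{equation}
for all $\C^1$ vector fields $Y$ on $M$. Thus $-mh$ is the mean curvature vector. In this case the monotonicity formula \cite[\S17]{simon} gives $|\Gamma\cap B_R(x)|\leq CR^m$.

If $w=e^\varphi$ is $\C^1$ near $\Gamma$, the first variation of $|\Gamma|_w$ along $Y$ is
\begin{equation}\label{eq:weighted-variation}
\int_\Gamma w^m\big(\diver_\Gamma Y+m\langle\nabla\varphi,Y\rangle\big)
=\int_\Gamma\big(\diver_\Gamma(w^mY)+m\langle\nabla^\perp\varphi,w^mY\rangle\big).
\end{equation}
Consequently
\begin{equation}\label{eq:Hw}
H_w=\frac mw\,|h+\nabla^\perp\varphi|,\qquad\cW(\Gamma)=\int_\Gamma|h+\nabla^\perp\varphi|^m .
\end{equation}

\subsection{The energy}
For vector fields $Y,Y'$ along $\Gamma$, define the semidefinite product
$$
(Y,Y')\coloneqq\int_\Gamma\Big(\langle Y^\perp,Y'^\perp\rangle+\frac{m-2}m\langle Y^\top,Y'^\top\rangle\Big),\qquad\|Y\|^2\coloneqq(Y,Y).
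$$
The usual $L^q$ norms on $\Gamma$ are written $\|\cdot\|_q$. A \emph{test function} is any $f\in\C^1(M)$ if $m\geq3$, and is the constant $f=1$ if $m=2$. Put
$$
\cD f\coloneqq fh-\frac2{m-2}\nabla^\top f,\qquad
\cE(f)\coloneqq\|\cD f\|^2=\int_\Gamma\big(|h|^2f^2+c\,|\nabla^\top f|^2\big),
$$
where $c\coloneqq4/(m(m-2))$, and the gradient terms are omitted if $m=2$. Applying \eqref{eq:first-variation} to $f^2Y$ gives
\begin{equation}\label{eq:pairing}
(\cD f,fY)=\frac1m\int_\Gamma f^2\diver_\Gamma Y .
\end{equation}

\subsection{Regularized weights}
For $y\in M$ and $s\geq0$ let
$$
\rho_{y,s}\coloneqq\sqrt{r_y^2+s^2},\qquad
X_{y,s}\coloneqq\nabla\log\rho_{y,s},\qquad
\Theta_{y,s}\coloneqq\frac{2s}{\rho_{y,s}^2}.
$$
For $0\leq\eps\leq1$ set
$$
\varphi_\eps(x)\coloneqq\psi(x)-\int_M\log\frac{\rho_{y,\eps}(x)}{\rho_{y,1}(o)}\,d\mu(y),\qquad w_\eps\coloneqq e^{\varphi_\eps}.
$$
As $\eps\downarrow0$, the weights $w_\eps$ increase to the weight $w_0=w$ of \eqref{eq:w}.

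\begin{lemma}\label{lem:weights}
For $\eps>0$ the function $\varphi_\eps$ is $\C^2$, and $\nabla\varphi_\eps=\nabla\psi-\int_MX_{y,\eps}\,d\mu(y)$. On any open set where $\mu$ has a bounded density, $\varphi_\eps\to\varphi_0$ in $\C^2_{\rm loc}$. Moreover $w^n$ is locally integrable.
\end{lemma}

\begin{proof}
Let $x$ range over a bounded set. Then $0\leq\nabla^2r_y(x)\leq C(1+1/r_y(x))g$, uniformly in $y$. This is clear if $r_y(x)\leq1$. Otherwise let $z$ be the point of the segment $xy$ at distance $1$ from $x$, and note that $r_z+r_y(z)$ touches $r_y$ from above at $x$. So for $\eps>0$ the integrand defining $\varphi_\eps$ and its first two derivatives are bounded uniformly in $y$, which gives the first assertion.

The same quantities are bounded by $C(1+r_y^{-2})$ independently of $\eps$, and converge uniformly as $\eps\to0$ where $r_y$ is bounded away from zero. Since $n\geq3$, the second assertion follows. Finally, if $\beta>0$, Jensen's inequality gives
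$$
w^n\leq\frac{e^{n\psi}}\beta\int_M\Big(\frac{\rho_{y,1}(o)}{r_y}\Big)^{n\beta}d\mu(y).
$$
As $\beta<1$, the integral of the last integrand over a fixed ball is bounded uniformly in $y$.
\end{proof}

\section{The Two Main Inequalities}\label{sec:two}

\subsection{The Hardy inequality}
The following computation is of the kind used in monotonicity formulas and in Carron's Hardy inequality for submanifolds \cite{carron}. Inequality \eqref{eq:bubble} appears in \cite{oai1,chen-ma}.

\begin{proposition}[Hardy inequality]\label{prop:hardy}
Let $\Gamma$ have bounded mean curvature. For every test function $f$, $y\in M$, and $s>0$,
\begin{align}
\cE(f)-(\cD f,fX_{y,s})&\geq\|\cD f-fX_{y,s}\|^2,\label{eq:hardy}\\
\cE(f)&\geq\int_\Gamma\Theta_{y,s}^2f^2.\label{eq:bubble}
\end{align}
\end{proposition}

\begin{proof}
We drop the subscripts. We have $X=\rho^{-2}\nabla(r^2/2)$ and $\rho^{-2}=|X|^2+\Theta^2/4$, while $\nabla^2(r^2/2)\geq g$ by Hessian comparison. Hence
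$$
\diver_\Gamma X\geq\frac m{\rho^2}-2|X^\top|^2=m|X^\perp|^2+(m-2)|X^\top|^2+\frac m4\Theta^2 .
$$
By \eqref{eq:pairing},
$$
(\cD f,fX)\geq\|fX\|^2+\frac14\int_\Gamma\Theta^2f^2 .
$$
Inserting this in the expansions of $\|\cD f-fX\|^2$ and of $\|\cD f-2fX\|^2\geq0$ gives \eqref{eq:hardy} and \eqref{eq:bubble} respectively.
\end{proof}

\subsection{The Sobolev inequality}
For $m\geq3$ put $p\coloneqq2m/(m-2)$. The inequality of Aubin \cite{aubin} and Talenti \cite{talenti} states that $c\int|\nabla f|^2\geq\sigma^{2/m}\|f\|_p^2$ for compactly supported Lipschitz functions on $\R^m$.

We call $\Gamma$ \emph{admissible} if it has bounded mean curvature and, when $m\geq3$, for each $\lambda'<\sigma^{2/m}$ there is $R>0$ such that
\begin{equation}\label{eq:local}
c\int_\Gamma|\nabla^\top f|^2\geq\lambda'\|f\|_p^2
\end{equation}
for all test functions supported in a ball of radius $R$. Smooth closed submanifolds are admissible, since they are almost Euclidean at small scales.

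For hypersurfaces and $m\geq3$, the next result is due to OpenAI \cite[Thm.~3.1]{oai1}. See Chen--Ma \cite{chen-ma} for higher codimension and Case--Mengesha \cite{case-mengesha} for space forms. We need it for varifolds, so we include a proof. It uses the balanced second variation of \cite{oai1}, a device going back to Hersch \cite{hersch} and Frank--Lieb \cite{frank-lieb}. We apply this directly to a minimizing sequence, in the spirit of Lions \cite{lions}.

\begin{proposition}[Sobolev inequality]\label{prop:sobolev}
Let $\Gamma$ be admissible. If $m\geq3$, then $\cE(f)\geq\sigma^{2/m}\|f\|_p^2$ for every test function $f$. For all $m\geq2$,
\begin{equation}\label{eq:willmore}
|\Gamma|^{\frac1m-\frac12}\,\|h\|_2\geq\sigma^{1/m}.
\end{equation}
\end{proposition}

\begin{proof}
If $m=2$, choose a point $y$ where $\Gamma$ has an approximate tangent plane, and let $s\to0$ in \eqref{eq:bubble}. This gives $\int_\Gamma|h|^2\geq\int_{\R^2}4(1+|x|^2)^{-2}dx=4\pi$.

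Let $m\geq3$. Then \eqref{eq:willmore} is the case $f=1$ of the first assertion. Suppose that this assertion fails. For small $\tau>0$, the quadratic form $\cE_\tau(f)\coloneqq\cE(f)+\tau\|f\|_2^2$ then satisfies
$$
0\leq\lambda\coloneqq\inf\{\cE_\tau(f):\|f\|_p=1\}<\sigma^{2/m}.
$$
Let $f_j$ be a minimizing sequence of test functions. After passing to a subsequence, the probability measures $\pi_j$ with density $|f_j|^p$ on $\Gamma$ converge weakly to a probability measure $\pi$, and $f_j^2$ converges weakly in $L^{p/2}(\Gamma)$ to a function $b\geq0$. We reach a contradiction in three steps.

\emph{Part 1: variations.}
Fix $\zeta\in\C^1(M)$. The functions
$$
G_j(t)\coloneqq\cE_\tau\big(f_j(1+t\zeta)\big)-\lambda\|f_j(1+t\zeta)\|_p^2
$$
are nonnegative and uniformly bounded in $\C^3$ on an interval about $0$, and $G_j(0)\to0$. Hence $G_j'(0)\to0$ and $\liminf G_j''(0)\geq0$. The first fact, applied to $\zeta^2$, says that the associated bilinear form satisfies $\cE_\tau(f_j,f_j\zeta^2)\to\lambda\int\zeta^2d\pi$. Since $\cE_\tau(f\zeta)=\cE_\tau(f,f\zeta^2)+c\int_\Gamma f^2|\nabla^\top\zeta|^2$, we obtain
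\begin{equation}\label{eq:limit}
\cE_\tau(f_j\zeta)\longrightarrow\lambda\int\zeta^2d\pi+c\int_\Gamma b\,|\nabla^\top\zeta|^2 .
\end{equation}
Next,
$$
\tfrac12G_j''(0)=\cE_\tau(f_j\zeta)-\lambda(p-1)\int\zeta^2d\pi_j+\lambda(p-2)\Big(\int\zeta\,d\pi_j\Big)^2 .
$$
As $p-2=cm$, it follows that
\begin{equation}\label{eq:poincare}
\int_\Gamma b\,|\nabla^\top\zeta|^2\geq m\lambda\int\zeta^2d\pi
\qquad\text{whenever}\quad\int\zeta\,d\pi=0 .
\end{equation}

\emph{Part 2: absence of concentration.}
Fix $\lambda'\in(\lambda,\sigma^{2/m})$. If $\zeta$ is supported in a small ball, then \eqref{eq:local} and \eqref{eq:limit} give
\begin{equation}\label{eq:reverse}
\lambda'\Big(\int|\zeta|^pd\pi\Big)^{2/p}\leq\lambda\int\zeta^2d\pi+c\int_\Gamma b\,|\nabla^\top\zeta|^2 .
\end{equation}
If $b=0$, this contradicts H\"older's inequality for any such $\zeta$ which is nonzero in $L^2(\pi)$. So $\int_\Gamma b>0$.

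Now take $0\leq\zeta\leq1$ supported in $B_R(x)$, with $\zeta(x)=1$ and $|\nabla\zeta|\leq2/R$. The last integral in \eqref{eq:reverse} is at most
$$
4R^{-2}\,|\Gamma\cap B_R(x)|^{2/m}\Big(\int_{\Gamma\cap B_R(x)}b^{p/2}\Big)^{2/p},
$$
which tends to zero with $R$. Thus $t\coloneqq\pi(\{x\})\leq1$ satisfies $\lambda't^{2/p}\leq\lambda t$, so $t=0$. Hence $\pi$ has no atoms.

\emph{Part 3: balancing.}
On $M\times(0,\infty)$ consider
$$
\Phi(y,s)\coloneqq\int\log\frac{r_y^2+s^2}s\,d\pi .
$$
Since $(r_y^2+s^2)/s\geq\max\{s,2r_y\}$ and $\pi$ has compact support, $\Phi\to\infty$ as $s\to\infty$ or $y\to\infty$. As $\pi$ has no atoms, there is $R\in(0,1)$ such that all balls of radius $R$ have $\pi$-measure at most $1/4$. For $s<1$ this gives $\Phi\geq\frac12\log(1/s)+2\log R$. So $\Phi$ has a minimum point $(y,s)$.

The vanishing of $d\Phi$ there means that the map
$$
x\longmapsto\frac{\big(2s\exp_y^{-1}x,\ r_y(x)^2-s^2\big)}{r_y(x)^2+s^2}
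$$
into the unit sphere of $T_yM\oplus\R$ has $\pi$-mean zero. This map is the composition of the $1$-Lipschitz map $\exp_y^{-1}$ with an inverse stereographic projection, whose conformal factor is $\Theta_{y,s}$. Its components $\zeta_i$ therefore satisfy $\sum\zeta_i^2=1$ and $\sum|\nabla^\top\zeta_i|^2\leq m\Theta_{y,s}^2$. Summing \eqref{eq:poincare} over $i$ and using \eqref{eq:bubble}, we find
$$
\lambda\leq\int_\Gamma b\,\Theta_{y,s}^2=\lim_j\int_\Gamma f_j^2\Theta_{y,s}^2\leq\lim_j\cE(f_j)=\lambda-\tau\int_\Gamma b<\lambda,
$$
which is the desired contradiction.
\end{proof}

\section{The Mean Curvature Inequality}\label{sec:pairing}

We now pass to the deformed metric. The next result contains Theorem~\ref{thm:CMC}. Its remainder term will identify the equality case of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:main}
Let $\Gamma$ be admissible and $\psi$ be $m$-convex. Suppose either that $\eps>0$, or that $\eps=0$ and $\mu$ has a bounded density near $\Gamma$. Then every test function satisfies
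\begin{equation}\label{eq:contraction}
\|\cD f+f\nabla\varphi_\eps\|^2\geq a^2\cE(f).
\end{equation}
Moreover, with $\cW$ computed for $w_\eps$ and
$\delta\coloneqq\int_M\|h-X_{y,\eps}^\perp\|_2^2\,d\mu(y)$,
\begin{equation}\label{eq:remainder}
\cW(\Gamma)^{1/m}\geq|\Gamma|^{\frac1m-\frac12}\Big(a\|h\|_2+\frac\delta{\|h\|_2}\Big)\geq a\sigma^{1/m}.
\end{equation}
If $\cW(\Gamma)=a^m\sigma$, then $\delta=0$, equality holds in \eqref{eq:willmore}, and $h+\nabla^\perp\varphi_\eps=ah$ almost everywhere on $\Gamma$.
\end{proposition}

\begin{proof}
Let $\eps>0$. Since $\psi$ is $m$-convex, \eqref{eq:pairing} gives $(\cD f,f\nabla\psi)\geq0$. So, by Lemma~\ref{lem:weights} and \eqref{eq:hardy},
\begin{equation}\label{eq:key}
\begin{aligned}
(\cD f,\cD f+f\nabla\varphi_\eps)
&\geq\cE(f)-\int_M(\cD f,fX_{y,\eps})\,d\mu(y)\\
&\geq a\,\cE(f)+\int_M\|\cD f-fX_{y,\eps}\|^2\,d\mu(y).
\end{aligned}
\end{equation}
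Under the density assumption, the resulting inequality passes to $\eps=0$ by Lemma~\ref{lem:weights} and Fatou's lemma. The Cauchy--Schwarz inequality now yields \eqref{eq:contraction}.

Next take $f=1$, so that $\cD f=h$ is normal to $\Gamma$, and put $k\coloneqq h+\nabla^\perp\varphi_\eps$. Then \eqref{eq:key} gives
$$
\|h\|_2\|k\|_2\geq\int_\Gamma\langle h,k\rangle\geq a\|h\|_2^2+\delta .
$$
By \eqref{eq:Hw} and H\"older's inequality, $\cW(\Gamma)^{1/m}=\|k\|_m\geq|\Gamma|^{1/m-1/2}\|k\|_2$. Together with \eqref{eq:willmore}, this proves \eqref{eq:remainder}.

If $\cW(\Gamma)=a^m\sigma$, then $\delta=0$ and every step is an equality. In particular $\|k\|_2=a\|h\|_2$ and $\int_\Gamma\langle h,k\rangle=a\|h\|_2^2$, so $\|k-ah\|_2=0$.
\end{proof}

\section{Extremal Cycles}\label{sec:extremal}

Following Almgren \cite{almgren}, we show that a cycle which violates a filling inequality produces one of small mean curvature. The proof of admissibility adapts an argument of \cite{oai2,lytchak}, and no regularity theory is needed.

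In this section $D\subset M$ is a compact domain with smooth boundary, and $w$ is any positive $\C^2$ function near $D$. We call $D$ a \emph{barrier} for $w$ if some neighborhood $N$ of $D$ has a Lipschitz retraction $\Pi\colon N\to D$ which does not increase $|\cdot|_w$ on integral currents of dimensions $m$ and $m+1$. Let $\cZ$ be the group of boundaries of integral $(m+1)$-currents in $D$. For $Z\in\cZ$ put
$$
V(Z)\coloneqq\inf\{|S|_w:\ S\text{ is an integral current in }D,\ \partial S=Z\}.
$$
We use the compactness and isoperimetric theorems of Federer--Fleming \cite[4.2.17, 4.4.2]{federer} in the following form. The infimum is attained, and $V(Z-Z')$ is a metric on $\cZ$ in which the sets $\{|Z|_w\leq C\}$ are compact.

Let $I\colon[0,\infty)\to[0,\infty)$ be continuous, $\C^1$ where it is positive, and zero at $0$. Given $T\in\cZ$ and $\eta\geq0$, define
\begin{equation}\label{eq:functional}
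\cF(Z)\coloneqq|Z|_w-\min\big\{I(V(Z)),\,I(V(T))+1\big\}+\eta\,V(Z-T).
\end{equation}
The truncation makes mass bounded along minimizing sequences, so $\cF$ has a minimizer in $\cZ$.

\begin{proposition}\label{prop:extremal}
Let $D$ be a barrier for $w$, and let $Z$ be a minimizer of $\cF$ with $I(V(Z))>0$. Then $Z$ is admissible, and $H_w\leq|I'(V(Z))|+\eta$ almost everywhere on $Z$.
\end{proposition}

\begin{proof}
Note that $Z\neq0$, since $I(0)=0$. Fix $\Lambda>|I'(V(Z))|+\eta$. If $S$ is an integral $(m+1)$-current in $N$, then $Z'\coloneqq\Pi_\#(Z+\partial S)=Z+\partial\Pi_\#S$ satisfies $|Z'|_w\leq|Z+\partial S|_w$ and $V(Z'-Z)\leq|S|_w$. Since $\cF(Z)\leq\cF(Z')$, we obtain
\begin{equation}\label{eq:almost}
|Z|_w\leq|Z+\partial S|_w+\Lambda|S|_w
\qquad\text{whenever $|S|_w$ is small enough.}
\end{equation}

Let $S$ be the current swept out by $Z$ in time $t$ under the flow of a vector field $Y$. By the area formula, $|S|_w\leq|t|\int_Zw^{m+1}|Y^\perp|+o(t)$. So the first variation \eqref{eq:weighted-variation} is at most $\Lambda\int_Zw^{m+1}|Y^\perp|$ in absolute value. Replacing $Y$ by $w^{-m}Y$, and writing $\varphi=\log w$, we get
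$$
\Big|\int_Z\big(\diver_ZY+m\langle\nabla^\perp\varphi,Y\rangle\big)\Big|\leq\Lambda\int_Zw\,|Y^\perp| .
$$
By duality, \eqref{eq:first-variation} holds with a normal field $h$ satisfying $m|h+\nabla^\perp\varphi|\leq\Lambda w$. Thus $H_w\leq\Lambda$, and we may let $\Lambda$ decrease to the stated bound.

It remains to prove \eqref{eq:local} when $m\geq3$. Let $f$ be supported in a ball $B$ of small radius $R$ which meets the support of $Z$. Below, $o(1)$ tends to zero with $R$, uniformly in $B$ and $f$. Normal coordinates identify $B$ with a Euclidean ball, on which $g$ is Euclidean and $w$ is constant up to factors $1+o(1)$.

For almost every $t>0$, the restriction $Z_t$ of $Z$ to $\{|f|>t\}$ is an integral current in $B$. Almgren's theorem \cite{almgren} states that an integral $(m-1)$-cycle in $\R^n$ bounds an integral current whose mass is at most that of the flat round $m$-disk with the same boundary mass. After projecting to $B$, we obtain a current $U_t$ in $B$ with $\partial U_t=\partial Z_t$ and
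$$
|U_t|\leq(1+o(1))\,|\B^m|\big(|\partial Z_t|/|\Sph^{m-1}|\big)^{m/(m-1)} .
$$
We claim that $|Z_t|\leq(1+o(1))|U_t|$. We may assume $|U_t|\leq|Z_t|$. Then the cone $S$ over $U_t-Z_t$ has mass at most $CR|Z_t|\leq CR|Z|$. So \eqref{eq:almost} applies and gives $|Z_t|_w\leq|U_t|_w+C'R|Z_t|$, which proves the claim.

Thus the superlevel sets of $|f|$ on $Z$ satisfy the isoperimetric inequality of $\R^m$ up to a factor $1+o(1)$. Let $v(t)\coloneqq|Z_t|$, and let $f^*$ be the radially decreasing function on $\R^m$ with distribution function $v$. The coarea formula and the Cauchy--Schwarz inequality give the usual P\'olya--Szeg\H o estimate
$$
\int_Z|\nabla^\top f|^2\geq\int_{\{v>0\}}\frac{|\partial Z_t|^2}{-v'(t)}\,dt\geq(1-o(1))\int_{\R^m}|\nabla f^*|^2 .
$$
Here $f^*$ is Lipschitz, because $-v'(t)\geq|\partial Z_t|/\sup|\nabla f|$ almost everywhere. The Aubin--Talenti inequality for $f^*$ now yields \eqref{eq:local}.
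\end{proof}

Barriers can be produced without leaving our class of weights.

\begin{lemma}\label{lem:barrier}
Let $R>1$, $0<\eps\leq1$, and $D\coloneqq B_R(o)$. There is a smooth convex function $\chi\geq0$ on $M$, vanishing on $B_{R-1}(o)$, such that $D$ is a barrier for $\hat w_\eps\coloneqq e^\chi w_\eps$.
\end{lemma}

\begin{proof}
Take $\chi=\chi_0(r_o)$, where $\chi_0$ is smooth and convex, vanishes on $(-\infty,R-1]$, and satisfies $\chi_0'(R)>\max_{\partial D}|\nabla\varphi_\eps|$. Then $\hat w_\eps$ increases radially near $\partial D$. Radial projection onto $D$ is $1$-Lipschitz for $g$. Near $D$ it does not increase $\hat w_\eps$, so it does not increase weighted mass.
\end{proof}

Since $\psi+\chi$ is $m$-convex whenever $\psi$ is, Proposition~\ref{prop:main} applies to $\hat w_\eps$.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:filling}}\label{sec:proofs}

Let $w$ be given by \eqref{eq:w} again, with $\psi$ an $m$-convex function. Put
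\begin{equation}\label{eq:I}
I(V)\coloneqq\big(\sigma a^m(m+1)^mV^m\big)^{\frac1{m+1}},
\qquad\text{so that}\qquad\Big(\frac{I'}m\Big)^mI=a^m\sigma .
\end{equation}
As $\sigma=(m+1)|\B^{m+1}|$, the inequality of Theorem~\ref{thm:filling} reads $|T|_w\geq I(|S|_w)$. Choose $R$ so that the given cycle $T$ lies in the interior of $B_{R-1}(o)$, and let $D$ and $\hat w_\eps$ be as in Lemma~\ref{lem:barrier}. Then $T\in\cZ$ by coning. We write $|\cdot|_\eps$ and $V_\eps$ for mass and filling volume with respect to $\hat w_\eps$. Note that $\hat w_\eps\geq\min_Dw_1>0$ on $D$.

\subsection{The inequalities}
We claim that
\begin{equation}\label{eq:regularized}
|Z|_\eps\geq I(V_\eps(Z))\qquad\text{for all }Z\in\cZ .
\end{equation}
Otherwise, form the functional \eqref{eq:functional} with $\eta=0$ and with a counterexample in place of $T$. Its minimum is negative, so a minimizer $Z$ satisfies $|Z|_\eps<I(V_\eps(Z))$. By Proposition~\ref{prop:extremal} and \eqref{eq:I}, $Z$ is admissible and
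$$
\cW(Z)\leq\Big(\frac{I'(V_\eps(Z))}m\Big)^m|Z|_\eps<a^m\sigma .
$$
This contradicts Proposition~\ref{prop:main}, and \eqref{eq:regularized} follows.

We may assume that $|T|_w<\infty$. Let $S_\eps$ be a filling which realizes $V_\eps(T)$. For $\eps\leq\eps'$ we have $w_{\eps'}\leq\hat w_\eps$, and so
$$
I\big(|S_\eps|_{w_{\eps'}}\big)\leq|T|_\eps\leq|T|_w .
$$
By compactness, $S_\eps$ converges along a sequence $\eps\to0$ to an integral current $S$ in $D$ with $\partial S=T$. Lower semicontinuity gives $I(|S|_{w_{\eps'}})\leq|T|_w$. Letting $\eps'\downarrow0$ and using monotone convergence proves Theorem~\ref{thm:filling}.

If $m=n-1$ and $T$ is the boundary of $\Omega$, then $\Omega$ is the only compactly supported filling of $T$, by the constancy theorem. This proves \eqref{eq:main}.

\subsection{The equality case for $\beta>0$}\label{sec:equality}
From now on $m=n-1$ and $T$ is the boundary of $\Omega$. For the configuration described in Theorem~\ref{thm:main}, $w$ is a constant multiple of $r_y^{-\beta}$ on a flat ball $B_\ell(y)$. Normalizing the constant to $1$, we have $|\Gamma|_w=\sigma\ell^{am}$ and $|\Omega|_w=\sigma\ell^{an}/(an)$, so equality holds.

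Conversely, suppose that equality holds and $\beta>0$. Since $w$ may be singular along $\Gamma$, we cannot vary $\Gamma$ directly. Instead we approximate it by penalized minimizers, as in the selection principle of Cicalese--Leonardi \cite{cl}.

\subsubsection{Approximation}
By Lemma~\ref{lem:weights}, $|\Omega|_w$ is finite, and hence so is $|\Gamma|_w$. Monotone convergence gives
$$
0\leq d_\eps\coloneqq|T|_\eps-I(V_\eps(T))\longrightarrow0 .
$$
Let $Z_\eps$ minimize \eqref{eq:functional} for the weight $\hat w_\eps$ and $\eta_\eps\coloneqq\sqrt{d_\eps}+\eps$. Since $\cF(Z_\eps)\leq\cF(T)=d_\eps$, inequality \eqref{eq:regularized} implies
$$
V_\eps(Z_\eps-T)\leq\sqrt{d_\eps},\qquad|Z_\eps|_\eps\leq I(V_\eps(Z_\eps))+d_\eps .
$$
In particular $V_\eps(Z_\eps)\to|\Omega|_w>0$. As the weights are uniformly positive, $Z_\eps\to T$ as currents, and the unweighted masses $|Z_\eps|$ are bounded. They are also bounded away from zero for small $\eps$, by lower semicontinuity.

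Proposition~\ref{prop:extremal} and \eqref{eq:I} show that $Z_\eps$ is admissible for small $\eps$, and that $\limsup\cW(Z_\eps)\leq a^m\sigma$. Let $h_\eps$ be the field $h$ of $Z_\eps$. By \eqref{eq:remainder} and \eqref{eq:willmore}, $\|h_\eps\|_2$ is bounded and the remainder $\delta$ tends to zero. So there is a sequence $\eps\to0$ along which
\begin{equation}\label{eq:good-y}
\int_{Z_\eps}|h_\eps-X_{y,\eps}^\perp|^2\longrightarrow0\qquad\text{for $\mu$-almost every }y .
\end{equation}

\subsubsection{Roundness}
Fix $y$ satisfying \eqref{eq:good-y}, and write $r=r_y$. Applying \eqref{eq:first-variation} to $r\nabla r$ gives $|Z_\eps|\leq\int_{Z_\eps}\langle h_\eps,r\nabla r\rangle$. Also $\langle X_{y,\eps}^\perp,r\nabla r\rangle\leq|\nabla^\perp r|^2$. Since $r$ is bounded on $D$,
$$
\int_{Z_\eps}|\nabla^\top r|^2=\int_{Z_\eps}\big(1-|\nabla^\perp r|^2\big)
\leq\int_{Z_\eps}\langle h_\eps-X_{y,\eps}^\perp,r\nabla r\rangle\longrightarrow0 .
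$$
Let $Y$ be a smooth vector field, compactly supported in $M\setminus\{y\}$ and orthogonal to $\nabla r$. In codimension one we have $|Y^\perp|\leq|Y||\nabla^\top r|$, so the flux of $Y$ through $Z_\eps$ tends to zero. Hence $\int_\Omega\diver Y=0$.

In polar coordinates about $y$, this says that the indicator function of $\Omega$ is independent of the angular variable. As its perimeter is finite, $\Omega$ is then, up to a null set, a union of concentric annuli which is locally finite away from $y$. Let $B_\ell(y)$ be the ball bounded by the outermost sphere. Then $|\partial B_\ell(y)|_w\leq|\Gamma|_w$ and $\Omega\subset B_\ell(y)$. So \eqref{eq:main}, applied to this ball, forces $\Omega=B_\ell(y)$ up to a null set.

This holds for $\mu$-almost every $y$. A ball in $M$ has only one center, as one sees by intersecting it with the geodesic through two supposed centers. Therefore $\mu$ is $\beta$ times the Dirac mass at $y$.

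\subsubsection{Flatness}
Now $\Gamma=\partial B_\ell(y)$ is smooth and $\mu$ vanishes near it. Since $\Omega$ minimizes $|\partial\Omega|_w-I(|\Omega|_w)$, the first variation gives $H_w=I'(|\Omega|_w)$, and so $\cW(\Gamma)=a^m\sigma$. We apply the equality statement of Proposition~\ref{prop:main} with $\eps=0$.

From $\delta=0$ we get $h=\nabla r/\ell$, and equality in \eqref{eq:willmore} then gives $|\Gamma|=\sigma\ell^m$. For a Jacobi field $J$ along a radial geodesic with $J(0)=0$, the ratio $|J(t)|/t$ is nondecreasing and starts at $|J'(0)|$. So $|\Gamma|=\sigma\ell^m$ forces all these ratios to be constant on $(0,\ell]$. Thus $\exp_y$ is an isometry from a Euclidean ball onto $B_\ell(y)$.

Finally, $h+\nabla^\perp\varphi_0=ah$ reduces to $\nabla^\perp\psi=0$. Hence, by the divergence theorem,
\begin{equation}\label{eq:psi}
\int_\Omega e^\psi\big(\Delta\psi+|\nabla\psi|^2\big)=0 .
\end{equation}
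An $(n-1)$-convex function is subharmonic, so $\psi$ is constant on the ball.

\subsection{The equality case for $\beta=0$}
Here $w_\eps=w=e^\psi$. By \eqref{eq:regularized}, $T$ itself minimizes \eqref{eq:functional} with $\eta=0$. So $\Gamma$ is admissible and $\cW(\Gamma)\leq\sigma$, and Proposition~\ref{prop:main} gives $\nabla^\perp\psi=0$ almost everywhere on $\Gamma$. Thus \eqref{eq:psi} holds, and $\nabla\psi=0$ almost everywhere in $\Omega$.

By the coarea formula, almost every slice of $\Omega$ by a level set $\{\psi=t\}$ vanishes. For such $t$, the weighted perimeters of $\Omega\cap\{\psi>t\}$ and $\Omega\cap\{\psi\leq t\}$ add up to $|\Gamma|_w$. Since $I$ is strictly subadditive, \eqref{eq:main} shows that one of these sets is null. Hence $\psi$ is constant almost everywhere on $\Omega$, and by continuity it takes the same value on $\Gamma$.

Consequently $\Omega$ gives equality in the unweighted inequality. By the rigidity theorem of \cite{oai1}, see also \cite[Thm.~1.2]{lytchak}, a bounded set of positive volume with this property agrees up to a null set with a region isometric to a Euclidean ball. Such a region is a flat geodesic ball of $M$. This completes the proof of Theorem~\ref{thm:main}.\qed

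\section{Two Applications}\label{sec:applications}

\subsection{$Q$-curvature}

\begin{proof}[Proof of Corollary~\ref{cor:Q}]
Put $d\mu^\pm\coloneqq\gamma_n^{-1}Q^\pm e^{nu}\,dy$. We may assume that $\beta\coloneqq\mu^+(\R^n)<1$. By \eqref{eq:normal}, $e^u$ has the form \eqref{eq:w} with $\mu=\mu^+$ and
$$
\psi(x)=\int_{\R^n}\log\frac{|x-y|}{\sqrt{1+|y|^2}}\,d\mu^-(y)+C' .
$$
The measure $\mu^-$ is finite and has a locally bounded density. So, as in Lemma~\ref{lem:weights}, $\psi$ is $\C^2$ and may be differentiated twice under the integral. The trace of $\nabla^2\log r=(g-2\,dr\otimes dr)/r^2$ on a hyperplane is at least $(n-3)/r^2\geq0$. Hence $\psi$ is $(n-1)$-convex, and Theorem~\ref{thm:main} gives the inequality.

For optimality, let $\mu^\pm$ have the prescribed masses and smooth densities with disjoint compact supports, and define $u$ by \eqref{eq:normal}. Shrink $\mu^+$ to the origin and translate $\mu^-$ to infinity. After multiplication by constants, $e^u$ converges to $|x|^{-\beta}$ locally uniformly off the origin. By Fatou's lemma and the inequality just proved, the isoperimetric ratio of $\B^n$ tends to the right side of \eqref{eq:main}.
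\end{proof}

\subsection{Spherical and hyperbolic cones}
For surfaces, the inequality of Bol and Alexandrov \cite[\S2]{bz} extends Huber's by measuring the excess of curvature over any constant $\kappa$. Our method gives an analogue in higher dimensions.

Let $m=n-1$, and let $s_\kappa$ solve $s''+\kappa s=0$, $s(0)=0$, $s'(0)=1$. Denote by $I_\kappa(V)$ the perimeter of the ball of volume $V$ about the vertex of the cone $dt^2+a^2s_\kappa(t)^2d\theta^2$. If $\kappa>0$, extend $I_\kappa$ by zero beyond the total volume of this cone. For a tangent hyperplane $P$, let $K_u(P)$ be the mean of the sectional curvatures of $e^{2u}g$ over the $2$-planes in $P$.

\begin{theorem}\label{thm:kappa}
Let $\psi$ be $(n-1)$-convex, let $\mu$ have a locally bounded density, and put $\varphi\coloneqq\log w$. Let $u\in\C^2(M)$, and let $D$ be a compact domain whose smooth boundary has positive mean curvature in $e^{2u}g$. Suppose that $\kappa\in\R$ and
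\begin{equation}\label{eq:kappa}
e^{2u}\big(K_u(P)-\kappa\big)\leq e^{2\varphi}K_\varphi(P)
\end{equation}
for all tangent hyperplanes $P$ over $D$. Then $|\partial\Omega|_{e^u}\geq I_\kappa(|\Omega|_{e^u})$ for every set $\Omega\subset D$ of finite perimeter.
\end{theorem}

\begin{proof}
Let $\Gamma\subset D$ be admissible, and along $\Gamma$ put
$$
A(u)\coloneqq\frac2m\tr_\Gamma\nabla^2u+|\nabla^\perp u|^2+\frac{m-2}m|\nabla^\top u|^2 .
$$
Averaging the conformal transformation law of sectional curvature gives $e^{2u}K_u=K_0-A(u)$ on the tangent planes of $\Gamma$. So \eqref{eq:kappa} says that $A(u)+\kappa e^{2u}\geq A(\varphi)$. Also, by \eqref{eq:pairing},
$$
\|\cD f+f\nabla u\|^2=\cE(f)+\int_\Gamma A(u)f^2,
$$
and likewise for $\varphi$. Take $f=e^{(m-2)u/2}$, for which the tangential part of $\cD f+f\nabla u$ contributes nothing. By \eqref{eq:contraction} and Proposition~\ref{prop:sobolev},
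\begin{equation}\label{eq:kappa-willmore}
\begin{aligned}
\int_\Gamma\Big(\frac{H_{e^u}^2}{m^2}+\kappa\Big)e^{mu}
&=\|\cD f+f\nabla u\|^2+\kappa\int_\Gamma e^{2u}f^2\\
&\geq\|\cD f+f\nabla\varphi\|^2\geq a^2\sigma^{2/m}|\Gamma|_{e^u}^{1-2/m}.
\end{aligned}
\end{equation}

Next, $D$ is a barrier for $e^u$. Indeed, the nearest point projection from a thin collar collapses the normal direction, and the weighted area element of the parallel hypersurfaces increases outward. Suppose that $\Omega$ violates the conclusion, and minimize \eqref{eq:functional} with $I=I_\kappa$, $T=\partial\Omega$, and $\eta=0$. By Proposition~\ref{prop:extremal} we obtain an admissible cycle $Z$ with $|Z|_{e^u}<I_\kappa$ and $H_{e^u}\leq|I_\kappa'|$, where $I_\kappa$ and $I_\kappa'$ are evaluated at $V(Z)$. In the model, $I_\kappa=\sigma(as_\kappa)^m$ and $I_\kappa'=ms_\kappa'/s_\kappa$. Therefore
$$
\frac{H_{e^u}^2}{m^2}+\kappa\leq\frac1{s_\kappa^2}=a^2\Big(\frac\sigma{I_\kappa}\Big)^{2/m}<a^2\Big(\frac\sigma{|Z|_{e^u}}\Big)^{2/m}
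$$
almost everywhere on $Z$, which contradicts \eqref{eq:kappa-willmore}.
\end{proof}

\begin{note}
In Huber's theorem only the curvature inside the disk is counted. For $n\geq3$ one cannot replace $\beta$ by $\mu(\overline\Omega)$ in \eqref{eq:main}. Indeed, the cone $|x|^{-2\beta}|dx|^2$ has positive scalar curvature when $0<\beta<1$, so small balls away from its vertex violate the Euclidean inequality.

We have not determined the equality cases of Theorems~\ref{thm:CMC}, \ref{thm:filling}, and~\ref{thm:kappa}, nor whether the mean convex domain in the last of these can be dispensed with. Also, since \eqref{eq:kappa} is a condition relative to $w^2g$, Theorem~\ref{thm:kappa} does not contain the hyperbolic comparison theorem of \cite{oai1,adnr}.
\end{note}

\begin{thebibliography}{99}

\bibitem{adnr} M. Agnoletto, M. F. Da Silva, S. Nardulli, and R. Resende, \emph{The generalized Cartan--Hadamard conjecture}, arXiv:2610.37817 (2026).

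\bibitem{almgren} F. Almgren, \emph{Optimal isoperimetric inequalities}, Indiana Univ. Math. J. \textbf{35} (1986), 451--547.

\bibitem{aubin} T. Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. \textbf{11} (1976), 573--598.

\bibitem{brendle} S. Brendle, \emph{Sobolev inequalities in manifolds with nonnegative curvature}, Comm. Pure Appl. Math. \textbf{76} (2023), 2192--2218.

\bibitem{bz} Yu. D. Burago and V. A. Zalgaller, \emph{Geometric inequalities}, Springer, 1988.

\bibitem{carron} G. Carron, \emph{In\'egalit\'es de Hardy sur les vari\'et\'es riemanniennes non-compactes}, J. Math. Pures Appl. \textbf{76} (1997), 883--891.

\bibitem{case-mengesha} J. S. Case and D. Mengesha, \emph{The sharp $L^2$-Michael--Simon inequality}, arXiv:2610.12309 (2026).

\bibitem{cqy} S.-Y. A. Chang, J. Qing, and P. C. Yang, \emph{On the Chern--Gauss--Bonnet integral for conformal metrics on $\R^4$}, Duke Math. J. \textbf{103} (2000), 523--544.

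\bibitem{chen-ma} H. Chen and L. Ma, \emph{Logarithmic Sobolev and exponential inequalities for submanifolds in Cartan--Hadamard manifolds}, arXiv:2611.01610 (2026).

\bibitem{cgw5} S. Chen, M. Ghomi, and P. Wang, \emph{The Cartan--Hadamard conjecture in dimension five}, arXiv:2609.11005 (2026).

\bibitem{cgw} S. Chen, M. Ghomi, and P. Wang, \emph{The isoperimetric inequality and CMC hypersurfaces in Cartan--Hadamard manifolds}, arXiv:2609.20517 (2026).

\bibitem{cl} M. Cicalese and G. P. Leonardi, \emph{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. \textbf{206} (2012), 617--643.

\bibitem{croke} C. B. Croke, \emph{A sharp four dimensional isoperimetric inequality}, Comment. Math. Helv. \textbf{59} (1984), 187--192.

\bibitem{federer} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{fiala} F. Fiala, \emph{Le probl\`eme des isop\'erim\`etres sur les surfaces ouvertes \`a courbure positive}, Comment. Math. Helv. \textbf{13} (1941), 293--346.

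\bibitem{frank-lieb} R. L. Frank and E. H. Lieb, \emph{A new, rearrangement-free proof of the sharp Hardy--Littlewood--Sobolev inequality}, in Spectral theory, function spaces and inequalities, Birkh\"auser, 2012, 55--67.

\bibitem{hersch} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem{huber} A. Huber, \emph{On the isoperimetric inequality on surfaces of variable Gaussian curvature}, Ann. of Math. \textbf{60} (1954), 237--247.

\bibitem{kleiner} B. Kleiner, \emph{An isoperimetric comparison theorem}, Invent. Math. \textbf{108} (1992), 37--47.

\bibitem{li-xu} M. Li and X. Xu, \emph{A sharp isoperimetric inequality and the top order $Q$-curvature}, preprint.

\bibitem{lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, I}, Rev. Mat. Iberoamericana \textbf{1} (1985), 145--201.

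\bibitem{lytchak} A. Lytchak, \emph{Euclidean filling inequalities in CAT(0) spaces}, arXiv:2611.13159 (2026).

\bibitem{oai1} OpenAI, \emph{Generalized Cartan--Hadamard isoperimetry and Euclidean equality rigidity}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{oai2} OpenAI, \emph{Sharp integral fillings in CAT(0) spaces}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{simon} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{talenti} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. \textbf{110} (1976), 353--372.

\bibitem{wang} Y. Wang, \emph{The isoperimetric inequality and $Q$-curvature}, Adv. Math. \textbf{281} (2015), 823--844.

\bibitem{weil} A. Weil, \emph{Sur les surfaces \`a courbure n\'egative}, C. R. Acad. Sci. Paris \textbf{182} (1926), 1069--1071.

\end{thebibliography}

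\end{document}
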